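\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\allowdisplaybreaks

\title{The optimal rate of equipartition for the Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

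\begin{document}

\begin{abstract}
We determine the rate at which solutions of the Allen-Cahn equation reach equipartition of energy. In every dimension, for elliptic and parabolic solutions with bounded energy and a $C^1$-bounded chemical potential, the discrepancy is of order $\ve|\log \ve|$ in $L^1$, and of order $\ve$ on the transition layer. Both rates are optimal, and no stability, multiplicity or regularity hypothesis is made on the interface. As a consequence, the phase transition spectrum converges to the volume spectrum at an explicit rate, uniformly in the number of parameters. The proof uses a quadratic compensated compactness inequality for the stress tensor and a differential inequality for the diffuse distance function.
\end{abstract}

\maketitle

\section{Introduction}

We prove a sharp quantitative form of the equipartition of energy for the Allen-Cahn equation in all dimensions. For the potential $W(u) = \frac12(1-u^2)^2$, the \textbf{energy density} and the \textbf{discrepancy} of a function $u$ are
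\[
e_\ve := \frac{\ve}{2}|\nabla u|^2 + \frac{W(u)}{\ve}, \qquad \xi_\ve := \frac{\ve}{2}|\nabla u|^2 - \frac{W(u)}{\ve}.
\]
The discrepancy measures the failure of a phase field to behave like a hypersurface. For a critical point of $E_\ve(u) := \int e_\ve$, the first variation of the associated varifold along a vector field $X$ is exactly $\int \xi_\ve \Div X$. The vanishing of $\xi_\ve$ as $\ve \to 0$ is therefore the central step in Ilmanen's proof of convergence to Brakke flow~\cite{Ilm} and in the proof of convergence to minimal and constant mean curvature hypersurfaces by Hutchinson and Tonegawa~\cite{HT}. It plays the same role in the extensions~\cite{Son,Ton,RS,MR,Wil}.

The positive part of $\xi_\ve$ is governed by Modica's inequality~\cite{Mod} and its variants~\cite{Che,HT}; it was recently shown to be $O(\ve)$ under a bound on the diffuse Willmore energy~\cite{Wil}. The negative part is created where sheets of the interface cross or approach each other. The works above show that it vanishes by passing to the limit, and they give no rate. Quantitative descriptions exist near a smooth flow of multiplicity one~\cite{FLS} and for stable solutions near a smooth limit~\cite{WW,CM}. To our knowledge, the rate for general solutions, whose limits may have singularities and higher multiplicity, was not known in any dimension $n \geq 2$.

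Our estimate holds for forced parabolic equations on Riemannian manifolds. We begin with the elliptic Euclidean case, in which constant functions $f$ correspond to the setting of~\cite{HT}.

\begin{theorem}\label{thm:elliptic}
Let $U \subset \bR^n$ be bounded and open, $n \geq 2$, let $K \subset U$ be compact, and let $F, \Lambda < \infty$. There exist $\ve_0 > 0$ and $C<\infty$ such that, if $0<\ve \leq \ve_0$ and $u, f \in C^\infty(U)$ satisfy
\[
-\ve \Delta u + \ve^{-1} W'(u) = f, \qquad \|f\|_{C^1(U)} \leq F, \qquad \int_U e_\ve \leq \Lambda,
\]
then, for every $b \in (0,1)$,
\[
\int_K |\xi_\ve| \leq C \ve |\log \ve| \qquad \text{and} \qquad \int_{K \cap \{|u| \leq 1-b\}} |\xi_\ve| \leq C b^{-2} \ve .
\]
\end{theorem}

Neither estimate can be improved.

\begin{theorem}\label{thm:sharp}
For every $n \geq 2$ there are $c>0$ and solutions $u_\ve$ in $B_2 \subset \bR^n$, with $f \equiv 1$ and uniformly bounded energy, such that for all small $\ve$
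\[
\int_{B_1} |\xi_\ve| \geq c\, \ve |\log \ve| \qquad \text{and} \qquad \int_{B_1 \cap \{|u_\ve| \leq 1/2\}} |\xi_\ve| \geq c\, \ve .
\]
The second lower bound also holds for a family of solutions with $f \equiv 0$ and uniformly bounded energy.
\end{theorem}

The same upper bounds hold in the setting of~\cite{Ilm}. They persist through all singularities of the flow, and the initial data need not be well prepared.

\begin{theorem}\label{thm:parabolic}
Let $M$ be a closed Riemannian manifold of dimension $n \geq 2$, let $0<t_1<t_2$, and let $\Lambda<\infty$. There exist $\ve_0>0$ and $C<\infty$ such that, for $0<\ve\leq\ve_0$, every solution of $\partial_t u = \Delta u - \ve^{-2}W'(u)$ with smooth initial data of energy at most $\Lambda$ satisfies
\[
\int_{t_1}^{t_2} \int_M |\xi_\ve| \leq C \ve |\log \ve|, \qquad \int_{t_1}^{t_2} \int_{\{|u| \leq 1-b\}} |\xi_\ve| \leq C b^{-2} \ve \quad \text{for } \; b \in (0,1).
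\]
\end{theorem}

Theorems~\ref{thm:elliptic} and~\ref{thm:parabolic} are cases of Theorem~\ref{thm:general}, where the dependence on the energy is explicit. After rescaling, that theorem shows that the discrepancy of an entire solution grows like a quantity of codimension two.

\begin{corollary}\label{cor:entire}
Let $v$ solve $\Delta v = W'(v)$ in $\bR^n$. If $R \geq R_n$, $\Lambda \geq 1$ and $\int_{B_{2R}} e_1 \leq \Lambda R^{n-1}$, then
\[
\int_{B_R} e_1 |\xi_1| \leq C_n \Lambda^2 R^{n-2}, \qquad \int_{B_R} |\xi_1| \leq C_n \Lambda^2 R^{n-2} \log R .
\]
\end{corollary}

Our last application concerns min-max theory. Let $\omega_p(M)$ denote the volume spectrum of a closed manifold, and let $c_\ve(p)$ be the $p$-parameter min-max value of $E_\ve$ introduced by Gaspar and Guaraco~\cite{GG1}. Their work and that of Dey~\cite{Dey} show that $c_\ve(p) \to \sigma \omega_p(M)$ for each fixed $p$, where $\sigma := \int_{-1}^1 \sqrt{2W} = \frac43$. Since $\ve\, \partial_\ve E_\ve(u) = \int \xi_\ve$, our estimate makes this convergence quantitative.

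\begin{corollary}\label{cor:widths}
Let $M$ be a closed connected Riemannian manifold of dimension $n \geq 3$. There exist $\tau_0>0$ and $C<\infty$ such that, for all $\ve>0$ and $p \geq 1$ with $\tau := \ve p^{1/n} \leq \tau_0$,
\[
\Bigl| \frac{c_\ve(p)}{\sigma\, \omega_p(M)} - 1 \Bigr| \leq C \tau |\log \tau| .
\]
\end{corollary}

In particular, the Weyl law of Liokumovich, Marques and Neves~\cite{LMN} holds for $\sigma^{-1} c_\ve(p)$ whenever $p \to \infty$ and $\ve p^{1/n} \to 0$. The Weyl law of~\cite{GG2} concerns the iterated limit in which $\ve \to 0$ first. The scale $\ve \sim p^{-1/n}$ is the correct threshold: since $c_\ve(p) \leq E_\ve(0)$, the ratio above tends to zero when $\ve p^{1/n} \to \infty$.

\subsection{Strategy of the proof}

Suppose for simplicity that $u$ is a critical point on a flat torus, and let $N := \ve \nabla u \otimes \nabla u$. The stress tensor $e_\ve I - N$ is divergence-free and its smallest eigenvalue is $-\xi_\ve$. Equipartition thus says that the stress is close to a singular matrix wherever it concentrates. Statements of this type for general divergence-free fields are due to De Philippis and Rindler~\cite{DPR} and to Gennaioli and Rindler~\cite{GR}. Firester and Tsiamis~\cite{FT} apply them to varifolds by evaluating, on the stress, a function which is non-positive on singular matrices.

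We use this technique with a function that is \emph{quadratic}, as in Tartar's compensated compactness~\cite{Tar}. The form $\rho^2 - |N|^2$ is non-positive whenever $\rho I - N$ is singular, so Plancherel's theorem bounds $\int (e_\ve^2 - |N|^2)$ from above by a multiple of $E_\ve(u)^2$. On the other hand, Modica's inequality gives $e_\ve^2 - |N|^2 \geq e_\ve |\xi_\ve|$ pointwise. As $e_\ve$ has size $\ve^{-1}$ on the transition layer, the rate $\ve$ follows there. To localize this argument, and to allow for curvature and time dependence, we replace the Fourier transform by the potential of the energy measure and use Bochner's formula in the manner of Reilly~\cite{Rei}. This is done in Proposition~\ref{prop:weighted}.

The weight $e_\ve$ decays exponentially away from the layer, whereas the discrepancy stays almost constant in the gap between two nearby sheets. We therefore pass to the diffuse distance function $d = \artanh u$, as in~\cite{ESS,Ilm}. Testing the equation for $|\nabla d|^2$ against a suitable function of $d$ bounds the discrepancy in $\{|d| \leq L\}$ by $L$ times the discrepancy on the layer, up to errors of lower order; see Proposition~\ref{prop:tails}. For $L \sim |\log \ve|$, the remaining region carries energy $O(\ve)$.

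\section{Preliminaries}\label{sec:prelim}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n \geq 2$, let $U \subset M$ be open, and let $Q = U \times I$ for a bounded open interval $I$. We consider smooth functions $u, f$ on $Q$ such that
\begin{equation}\label{eqn:AC}
\ve\, \partial_t u = \ve \Delta u - \ve^{-1} W'(u) + f, \qquad |f| + |\nabla f| + |\partial_t f| \leq F, \qquad \sup_{t \in I} \int_U e_\ve(\cdot, t) \leq \Lambda,
\end{equation}
where $\Lambda \geq 1$. We abbreviate $e = e_\ve$ and $\xi = \xi_\ve$. The constants $C, c>0$ may depend on $M$, $Q$, $F$ and on the compact subset of $Q$ under consideration, but never on $u$, $\ve$ or $\Lambda$. We always assume that $\ve$ is small in terms of the same data. With $\cL := \ve^2(\partial_t - \Delta)$, the equation reads
\[
\cL u = -W'(u) + \ve f .
\]

We first bound the discrepancy from above. This is a local parabolic version of Modica's inequality, and the concave correction in the proof is the device of~\cite{Che,HT}.

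\begin{lemma}\label{lem:pointwise}
On every compact subset of $Q$, we have $|u| \leq 1 + C\ve$ and $\xi \leq C$.
\end{lemma}

\begin{proof}
Let $\chi \in C_c^\infty(Q;[0,1])$ equal $1$ on the compact set. On $\{\chi>0\}$, the function $b := \ve \chi^{-2}$ satisfies
\[
b \geq \ve, \qquad \ve |\nabla b| \leq C \ve^{1/2} b^{3/2}, \qquad |\cL b| \leq C b^2,
\]
and it tends to infinity at the boundary. Let $B \geq 1$ be a large constant. Since $W'(1+v) \geq 4v + 6v^2$ for $v \geq 0$, at a positive maximum of $u - 1 - Bb$ we would have
\[
0 \leq \cL(u - Bb) \leq -4Bb - 6B^2b^2 + \ve F + CBb^2 < 0 .
\]
Hence $u \leq 1 + Bb$. The same argument applies to $-u$, which proves the first bound.

We may now assume that $|u| \leq 1 + C\ve$ and $u^2 \leq \frac32$ on $\spt \chi$. Set $z := \ve |\nabla u|$ and $P := \ve \xi = \frac12 z^2 - W(u)$. Bochner's formula gives
\begin{equation}\label{eqn:P}
\cL P = -\ve^4 |\nabla^2 u|^2 + (W')^2 - \ve f W' + \ve^3 \nabla f \cdot \nabla u - \ve^4 \Ric(\nabla u, \nabla u).
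\end{equation}
Let $A := Bb$, for a new large constant $B$, and let $G := A(2-u^2)$. Suppose that $P - G$ has a positive maximum. At that point $z^2 \geq 2W + A$, and $\nabla P = \nabla G$ means that
\[
\ve^2 \nabla^2 u\, \nabla u = (W' - 2Au) \nabla u + (2-u^2) \nabla A .
\]
Because $|W'| \leq Cz$ and $A \leq A^{1/2} z$, it follows that
\[
\ve^4 |\nabla^2 u|^2 \geq (W' - 2Au)^2 - C(1 + A^{1/2})\, \ve |\nabla A| \geq (W' - 2Au)^2 - C B^{-1/2} A^2 .
\]
Moreover, Young's inequality and $A \geq B\ve$ give
\[
\cL G = (2-u^2) \cL A - 2Au\, \cL u + 2Az^2 + 4u \ve^2 \nabla A \cdot \nabla u \geq 2Au W' + \tfrac32 A z^2 - C B^{-1} A^2 .
\]
The last two terms of~\eqref{eqn:P} are at most $C\ve^2(1+z^2) \leq \frac12 A z^2 + CB^{-1}A^2$. Combining these estimates with $z^2 \geq 2W + A$, we obtain
\[
0 \leq \cL(P-G) \leq A(2uW' - 2W) + \ve F |W'| - A^2 + C B^{-1/2} A^2 .
\]
If $|u| \leq 1$, then $2uW' - 2W \leq -(1-u^2)$ and $|W'| \leq 2(1-u^2)$, so the first two terms have non-positive sum once $B \geq 2F$. If $|u|>1$, then $|W'| \leq C\ve$ and their sum is at most $CB^{-1}A^2$. In both cases we reach a contradiction for large $B$. Thus $\ve \xi \leq G \leq 2B\ve$ where $\chi = 1$.
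\end{proof}

All our estimates are local, so we shrink $Q$ and assume from now on that
\begin{equation}\label{eqn:standing}
|u| \leq 2, \qquad \xi \leq C_0 \qquad \text{in } \; Q .
\end{equation}

\subsection{The stress tensor and its conservation laws}

We absorb the forcing term into the energy density by setting
\[
\rho := e - fu + C_0 + 2F, \qquad N := \ve \nabla u \otimes \nabla u, \qquad S := \rho\, g - N, \qquad J := \ve\, \partial_t u\, \nabla u ,
\]
and we call $S$ the \textbf{stress tensor}. Tensors carry the Hilbert-Schmidt norm, so that $|N| = \ve|\nabla u|^2 = e + \xi$. By~\eqref{eqn:standing},
\begin{equation}\label{eqn:cone}
e \leq \rho \leq e + C, \qquad \rho - |N| \geq 0, \qquad \rho - |N| \geq |\xi| - C .
\end{equation}
Direct differentiation gives $\Div(e\, g - N) = (f - \ve \partial_t u) \nabla u$ and $\partial_t e = \Div J + (f - \ve \partial_t u)\partial_t u$. Therefore,
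\begin{equation}\label{eqn:conservation}
\Div S = -J - u \nabla f, \qquad \partial_t \rho = \Div J - \ve (\partial_t u)^2 - u\, \partial_t f .
\end{equation}

The next lemma collects two standard consequences. The second is the Huisken-Ilmanen density bound~\cite{Hui,Ilm}, which we prove in order to track the dependence on $\Lambda$.

\begin{lemma}\label{lem:density}
For every compact set $K \subset Q$, there are $r_0>0$ and $C$ such that
\[
\iint_K \bigl( \ve (\partial_t u)^2 + |J| \bigr) \leq C\Lambda, \qquad \int_{B_r(y)} \rho(\cdot, t_0) \leq C \Lambda r^{n-1} \quad \text{for } \; (y,t_0) \in K, \; r \leq r_0 .
\]
\end{lemma}

\begin{proof}
Let $\zeta \in C_c^\infty(Q)$ equal $1$ on $K$. We test the second equation of~\eqref{eqn:conservation} with $\zeta^2$ and use $2|\zeta J \cdot \nabla \zeta| \leq \frac12 \zeta^2 \ve (\partial_t u)^2 + 2\rho |\nabla \zeta|^2$. This bounds the integral of $\ve(\partial_t u)^2$, and $2|J| \leq \ve (\partial_t u)^2 + \rho$ completes the first estimate.

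Next, let $\varphi$ be the square of a smooth function with compact support in space. The first equation of~\eqref{eqn:conservation} gives $\int S : \nabla^2 \varphi = \int (J + u\nabla f) \cdot \nabla \varphi$. Adding this to the second one, we find
\begin{align*}
\frac{d}{dt} \int \varphi \rho &= \int \Bigl( \rho\, \partial_t \varphi + S : \nabla^2 \varphi - 2 J \cdot \nabla \varphi - \varphi \ve (\partial_t u)^2 - u \nabla f \cdot \nabla \varphi - \varphi u\, \partial_t f \Bigr) \\
&\leq \int \Bigl( \rho (\partial_t \varphi + \Delta \varphi) - \varphi\, N : \nabla^2 \log \varphi \Bigr) + C \int (\varphi + |\nabla \varphi|) .
\end{align*}
Let $R := \dist(\cdot, y)$, $\tau := t_0 + r^2 - t$ and $\Gamma := \tau^{-\frac{n-1}{2}} e^{-R^2/4\tau}$. Since $\nabla^2 (R^2/2) = g + O(R^2)$, near $y$ we have
\[
\rho(\partial_t \Gamma + \Delta \Gamma) - \Gamma\, N : \nabla^2 \log \Gamma \leq \Gamma\, \frac{|N| - \rho}{2\tau} + C \rho\, \Gamma \frac{R^2}{\tau} \leq C \rho\, (\tau^{-1/2} \Gamma + 1).
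\]
The last step uses~\eqref{eqn:cone} and treats the cases $R^2 \leq \tau^{1/2}$ and $R^2 > \tau^{1/2}$ separately. We take $\varphi = \theta(R)^2 \Gamma$, where the cutoff $\theta$ equals $1$ on $[0,r_0]$ and vanishes beyond $2r_0$. The terms containing derivatives of $\theta$ are bounded by $C\rho$, and $\int (\varphi + |\nabla \varphi|) \leq C$. Thus $Y := \int \varphi \rho$ satisfies
\[
Y' \leq C \tau^{-1/2} Y + C\Lambda \quad \text{on } \; [t_0 - r_0^2, t_0], \qquad Y(t_0 - r_0^2) \leq C\Lambda .
\]
Gronwall's lemma gives $Y(t_0) \leq C\Lambda$. Since $\varphi(\cdot,t_0) \geq c\, r^{1-n}$ on $B_r(y)$, the second estimate follows.
\end{proof}

\section{Compensated compactness and the decay of the discrepancy}

We begin with an inequality that does not involve the equation.

\begin{lemma}\label{lem:quadratic}
Let $\rho$ be a smooth function and $N$ a smooth symmetric $2$-tensor on $M$, and let $\psi$ solve $\psi - \Delta \psi = \rho$. Then,
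\[
\int_M (\rho^2 - |N|^2) \leq 2 \int_M \Div(\rho\, g - N) \cdot \nabla \psi + C \int_M \rho\, \psi ,
\]
where $C$ depends only on a lower bound for the Ricci curvature.
\end{lemma}

\begin{proof}
Expanding $|N + \nabla^2 \psi|^2 \geq 0$ gives $-|N|^2 \leq 2 N : \nabla^2 \psi + |\nabla^2 \psi|^2$. Integration by parts and Bochner's formula show that
\[
\int N : \nabla^2 \psi = \int \rho \Delta \psi + \int \Div(\rho\, g - N) \cdot \nabla \psi, \qquad \int |\nabla^2 \psi|^2 = \int (\Delta \psi)^2 - \int \Ric(\nabla \psi, \nabla \psi).
\]
Consequently,
\[
\int (\rho^2 - |N|^2) \leq 2 \int \Div(\rho\, g - N) \cdot \nabla \psi + \int (\rho + \Delta \psi)^2 - \int \Ric(\nabla \psi, \nabla \psi).
\]
It remains to note that $\rho + \Delta \psi = \psi$ and $\int (\psi^2 + |\nabla \psi|^2) = \int \rho\, \psi$.
\end{proof}

For a solution with an interface, $\int \rho^2$ and $\int |N|^2$ both have size $\ve^{-1}$. We now show that their difference stays bounded.

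\begin{proposition}\label{prop:weighted}
For every compact set $K \subset Q$, we have $\iint_K e\, |\xi| \leq C \Lambda^2$.
\end{proposition}

\begin{proof}
Let $\zeta \in C_c^\infty(Q;[0,1])$ equal $1$ on $K$. At each time, let $\psi$ solve $\psi - \Delta \psi = \zeta \rho$ on $M$. The Green function of $1 - \Delta$ is positive and bounded by $C \dist^{\frac32 - n}$, in every dimension $n \geq 2$. Summing the density bound of Lemma~\ref{lem:density} over dyadic annuli therefore gives
\begin{equation}\label{eqn:psi}
0 \leq \psi \leq C\Lambda, \qquad \int_M |\nabla \psi|^2 \leq \int_M \zeta \rho\, \psi \leq C \Lambda^2 .
\end{equation}
We apply Lemma~\ref{lem:quadratic} to $\zeta \rho$ and $\zeta N$ and integrate in time. By~\eqref{eqn:conservation},
\begin{equation}\label{eqn:three}
\iint \zeta^2 (\rho^2 - |N|^2) \leq 2 \iint \bigl( -\zeta J - \zeta u \nabla f + S \nabla \zeta \bigr) \cdot \nabla \psi + C\Lambda^2 .
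\end{equation}
For the first term, we integrate by parts and use the second equation of~\eqref{eqn:conservation}:
\[
-\int_M \zeta J \cdot \nabla \psi = \int_M \psi\, \partial_t(\zeta \rho) + \int_M \psi \Bigl( \zeta \ve (\partial_t u)^2 + \zeta u\, \partial_t f - \rho\, \partial_t \zeta + J \cdot \nabla \zeta \Bigr).
\]
Since $(1-\Delta)^{-1}$ is symmetric, $\int \psi\, \partial_t (\zeta \rho) = \frac12 \frac{d}{dt} \int \psi \zeta \rho$, whose integral in time is zero. The time integral of the remaining terms is at most $C\Lambda^2$, by~\eqref{eqn:psi} and Lemma~\ref{lem:density}. The second term of~\eqref{eqn:three} is at most $C\Lambda$, by~\eqref{eqn:psi}. For the third, the symmetry of $S$ gives
\[
\iint S \nabla \zeta \cdot \nabla \psi = -\iint \psi \bigl( \Div S \cdot \nabla \zeta + S : \nabla^2 \zeta \bigr) \leq C \Lambda \iint_{\spt \zeta} (|J| + 1 + \rho) \leq C \Lambda^2 .
\]
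Hence $\iint \zeta^2 (\rho^2 - |N|^2) \leq C\Lambda^2$. Finally,~\eqref{eqn:cone} shows that
\[
\rho^2 - |N|^2 \geq e\, (\rho - |N|) \geq e\, |\xi| - C e ,
\]
and $\iint_Q e \leq C \Lambda$.
\end{proof}

\subsection{The tails of the transition layer}

On $\{|u|<1\}$, we introduce the \textbf{diffuse distance} $d$ and the related quantities
\[
d := \artanh u, \qquad s := 1 - u^2 = \sech^2 d, \qquad a := \ve^2 |\nabla d|^2, \qquad \delta := 1 - a .
\]
We also regard $u$ and $s$ as functions of $d$, so that $u' = s$ and $(s^2)' = -4us^2$. Compactly supported functions of $d$ are extended by zero to $\{|u| \geq 1\}$. In these variables,
\begin{equation}\label{eqn:d}
e = \frac{s^2(1+a)}{2\ve}, \qquad \xi = -\frac{s^2 \delta}{2\ve}, \qquad \cL d = 2u\delta + \frac{\ve f}{s} .
\end{equation}
We integrate with respect to the measure $dm := \ve^{-1}\, d\!\Vol\, dt$ on $Q$. Writing $\delta = \delta_+ - \delta_-$, the energy bound and~\eqref{eqn:standing} give
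\begin{equation}\label{eqn:m}
m(Q) \leq \frac{C}{\ve}, \qquad \int_{\{|u|<1\}} s^2 \, dm \leq C\Lambda, \qquad \delta_- \leq \frac{2C_0 \ve}{s^2} .
\end{equation}

Let $B \geq 2C_0$ be a large constant, to be fixed in Lemma~\ref{lem:volume}, and let $L$ be the largest integer such that $s(L+1)^2 \geq B \ve \Lambda$. Throughout this subsection, we assume that $\ve \Lambda$ is small enough for $L \geq 3$ to hold. Since $s$ decays exponentially,
\begin{equation}\label{eqn:L}
L \leq C \log \frac{1}{\ve \Lambda}, \qquad s(L-2)^2 \leq C B \ve \Lambda, \qquad \sum_{j=0}^{L} \frac{\ve}{s(j+1)^2} \leq \frac{C}{B}.
\end{equation}
On $\{|d| \leq L+1\}$ we have $\ve s^{-2} \leq B^{-1}$, and hence $a \leq 2$ and $|\delta| \leq 1$.

\begin{lemma}\label{lem:volume}
If $B$ is large enough in terms of $F$ and $C_0$, then for every compact set $K \subset Q$,
\[
m\bigl(K \cap \{ j \leq |d| \leq j+1 \}\bigr) \leq C \Lambda \qquad \text{for } \; j = 0, \dots, L-1 .
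\]
\end{lemma}

\begin{proof}
The case $j=0$ follows from~\eqref{eqn:m}. Let $\zeta \in C_c^\infty(Q;[0,1])$ equal $1$ on $K$, and set
\[
A_j := \int_{\{j<|d|<j+1\}} \zeta a \, dm, \qquad 0 \leq j \leq L,
\]
so that $A_0 \leq C\Lambda$. For $1 \leq j \leq L$, let $\beta$ be the odd function with $\beta(d) = \min\{d, 1, (j+1-d)_+\}$ for $d \geq 0$. It has a compactly supported primitive $\tilde\beta$ with $|\tilde\beta| \leq L$. Integration by parts gives
\[
\int \zeta \beta\, \cL d \, dm = A_0 - A_j + \ve^2 \int \bigl( \beta\, \nabla d \cdot \nabla \zeta - \tilde\beta\, \partial_t \zeta \bigr) dm ,
\]
and the last term is bounded by $C(\ve + \ve^2 L)\, m(Q) \leq C$. We insert the equation~\eqref{eqn:d} and use $\beta u \geq 0$ and~\eqref{eqn:m} to obtain
\[
A_j + 2 \int \zeta \beta u\, \delta_+ \, dm \leq C\Lambda + (4C_0 + F) \int \zeta |\beta| \frac{\ve}{s^2} \, dm .
\]
The part of the last integral over $\{|d| \leq 1\}$ is at most $C\Lambda$. Elsewhere, we use $1 \leq a + \delta_+$ and $|\beta| \leq 2\beta u$, together with the fact that $a = 0$ almost everywhere on each level set of $d$. By~\eqref{eqn:L}, this part is at most
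\[
\frac{C}{B} \max_{1 \leq i \leq L} A_i + \frac{2}{B} \int \zeta \beta u\, \delta_+ \, dm ,
\]
where $C$ is an absolute constant. For large $B$, we conclude that
\[
A_j + \int \zeta \beta u\, \delta_+ \, dm \leq C\Lambda + \tfrac12 \max_{1 \leq i \leq L} A_i .
\]
Taking the maximum over $j$ gives $A_j \leq C\Lambda$ for all $j \leq L$. The case $j = L$ then gives $\int_{\{1 \leq |d| \leq L\}} \zeta \delta_+ \, dm \leq C\Lambda$. The lemma follows from $1 \leq a + \delta_+$.
\end{proof}

We now regard $B$ as fixed. Far from the layer, the whole energy is small.

\begin{lemma}\label{lem:bulk}
For every compact set $K \subset Q$, we have $\iint_{K \cap \{|u| \geq \tanh(L-1)\}} e \leq C \ve \Lambda^2$.
\end{lemma}

\begin{proof}
Let $u_0 := \tanh(L-2)$ and $u_1 := \tanh(L-1)$. Let $\theta$ be the odd continuous function which vanishes on $[0,u_0]$, is affine on $[u_0,u_1]$, and equals $u - 1$ for $u \geq u_1$. Then $|\theta'| \leq C$ and $\theta W' \geq c\, \theta^2$, while $\theta W' \geq c\, W$ for $u_1 \leq |u| \leq 2$. Let $\Theta$ be the primitive of $\theta$ vanishing at $0$, and let $\zeta$ be a cutoff function as above. Testing $\cL u + W'(u) = \ve f$ with $\zeta \theta(u)$ gives
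\[
\int \zeta \bigl( \theta' \ve^2 |\nabla u|^2 + \theta W' \bigr) dm = \int \zeta \ve f \theta \, dm + \ve^2 \int \Theta\, (\partial_t \zeta + \Delta \zeta)\, dm \leq \frac12 \int \zeta \theta W' \, dm + C\ve .
\]
The derivative $\theta'$ is negative only on $\{L-2 < |d| < L-1\}$. On this set, $\ve^2 |\nabla u|^2 = s^2 a \leq C\ve\Lambda$ by~\eqref{eqn:L}, so Lemma~\ref{lem:volume} bounds its contribution by $C\ve\Lambda^2$. Hence
\[
\int_{\{|u| \geq u_1\}} \zeta \bigl( \ve^2 |\nabla u|^2 + W(u) \bigr) dm \leq C \ve \Lambda^2 ,
\]
which is the assertion.
\end{proof}

It remains to treat the intermediate region, which is the source of the logarithm.

\begin{proposition}\label{prop:tails}
For every compact set $K \subset Q$, we have $\iint_{K \cap \{|d| \leq L-1\}} |\xi| \leq C L\, \ve \Lambda^2$.
\end{proposition}

\begin{proof}
Let $\zeta \in C_c^\infty(Q;[0,1])$ equal $1$ on $K$. In view of~\eqref{eqn:d}, we have to bound the integral of $\zeta s^2 |\delta|\, dm$. Proposition~\ref{prop:weighted} gives the first of the following estimates, and~\eqref{eqn:m} with Lemma~\ref{lem:volume} gives the second:
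\begin{equation}\label{eqn:known}
\int_{\{|d| \leq 1\}} \zeta |\delta| \, dm \leq C \ve \Lambda^2, \qquad \int_{\{|d| \leq L\}} \zeta s^2 \delta_- \, dm \leq C L \ve \Lambda .
\end{equation}

\smallskip \noindent \textbf{Step 1.}
We construct the test function. Let $\kappa$ be the odd function with $\kappa(d) = (L-1)d$ on $[0,1]$ and $\kappa(d) = (L-d)_+$ on $[1,\infty)$, and let
\[
\varphi(d) := \int_{|d|}^\infty s^2 \kappa .
\]
This function is even, non-negative, of class $C^{1,1}$ and supported in $[-L,L]$. It satisfies
\[
\varphi + |\varphi'| \leq CLs^2, \qquad \varphi' = -s^2\kappa, \qquad \varphi'' + 4u\varphi' = -s^2 \kappa' .
\]
In particular, $\varphi'' + 4u\varphi' = s^2$ for $1<|d|<L$. For $1 \leq d \leq L$, the monotonicity of $u$ in $d$ shows that
\[
-\varphi'(d) = \int_d^L \bigl( 4us^2\kappa + s^2 \bigr) \geq 4u(d) \varphi(d) + \int_d^L s^2 .
\]
Hence $-2u(\varphi' + 4u\varphi)$ is non-negative for $|d| \geq 1$, and it is at least $c\, s^2$ for $1 \leq |d| \leq L-1$. Consider
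\[
Z := a\delta\, (\varphi'' + 4u\varphi') - 2u\delta^2 (\varphi' + 4u\varphi).
\]
Since $a \leq 2$ and $a\delta_+ + \delta_+^2 = \delta_+$, the preceding bounds imply that, almost everywhere,
\begin{equation}\label{eqn:Z}
Z \geq c\, s^2 \delta_+ \mathbf{1}_{\{1<|d| \leq L-1\}} - 2 s^2 \delta_- \mathbf{1}_{\{|d| \leq L\}} - CL |\delta|\, \mathbf{1}_{\{|d| \leq 1\}} .
\end{equation}

\smallskip \noindent \textbf{Step 2.}
We show that $\int \zeta Z \, dm \leq CL\ve\Lambda$. By Bochner's formula and~\eqref{eqn:d},
\[
\cL \delta = 2\ve^4 |\nabla^2 d|^2 + 2\ve^4 \Ric(\nabla d, \nabla d) - 2\ve^2 \nabla d \cdot \nabla \Bigl( 2u\delta + \frac{\ve f}{s} \Bigr).
\]
We have $\nabla (f/s) = (\nabla f + 2uf \nabla d)/s$, and $a \leq 2$ on $\{|d| \leq L\}$. On this set, therefore,
\[
\cL \delta + 4\ve^2 \nabla d \cdot \nabla (u\delta) \geq -\frac{C\ve}{s} .
\]
We multiply by $\zeta \varphi(d)$ and move all derivatives off $\delta$. The terms in which $\zeta$ is differentiated are bounded pointwise by $CL\ve s^2$, so they contribute at most $CL\ve\Lambda$. We are left with
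\[
\int \zeta \delta \Bigl[ a(\varphi'' + 4u\varphi') + (\varphi' + 4u\varphi)\, \ve^2 \Delta d + \varphi' \ve^2 \partial_t d \Bigr] dm \leq CL\ve \int_{\{|d| \leq L\}} \zeta s \, dm + CL\ve\Lambda .
\]
Substituting $\ve^2 \Delta d = \ve^2 \partial_t d - 2u\delta - \ve f/s$, and using $s\, \partial_t d = \partial_t u$ and $|\delta| \leq 1$, we arrive at
\[
\int \zeta Z \, dm \leq CL \int_{\{|d| \leq L\}} \zeta \bigl( \ve s + \ve^2 s\, |\partial_t u| \bigr) dm + CL\ve\Lambda .
\]
By Lemma~\ref{lem:volume}, $\int_{\{|d| \leq L\}} \zeta s \, dm \leq C\Lambda \sum_{j \geq 0} s(j) \leq C\Lambda$. By~\eqref{eqn:m} and Lemma~\ref{lem:density},
\[
\int_{\{|d| \leq L\}} \zeta \ve^2 s\, |\partial_t u| \, dm \leq \ve \Bigl( \int_{\{|u|<1\}} s^2 \, dm \Bigr)^{\frac12} \Bigl( \iint \zeta\, \ve (\partial_t u)^2 \Bigr)^{\frac12} \leq C \ve \Lambda .
\]
This proves the bound on $\int \zeta Z\, dm$.

\smallskip \noindent \textbf{Step 3.}
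Integrating~\eqref{eqn:Z} against $\zeta\, dm$, and using Step 2 and~\eqref{eqn:known}, we obtain
\[
\int_{\{1<|d| \leq L-1\}} \zeta s^2 \delta_+ \, dm \leq C L \ve \Lambda^2 .
\]
Adding the two estimates~\eqref{eqn:known} finishes the proof.
\end{proof}

\section{Proof of the main theorems}

We can now state the general estimate, from which the upper bounds of the introduction follow.

\begin{theorem}\label{thm:general}
Let $M$ and $Q = U \times I$ be as in Section~\ref{sec:prelim}, let $K \subset Q$ be compact, and let $F<\infty$. There exist $\ve_0>0$ and $C<\infty$, depending only on $M$, $Q$, $K$ and $F$, such that every solution of~\eqref{eqn:AC} with $0<\ve \leq \ve_0$ and $\Lambda \geq 1$ satisfies
\[
\iint_K e_\ve\, |\xi_\ve| \leq C \Lambda^2, \qquad \iint_K |\xi_\ve| \leq C \ve \Lambda^2 \log \Bigl( 2 + \frac{1}{\ve\Lambda} \Bigr).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:pointwise}, the bounds~\eqref{eqn:standing} hold on a smaller cylinder containing $K$. The first estimate is then Proposition~\ref{prop:weighted}. If $\ve\Lambda$ is small enough that $L \geq 3$, the second estimate follows from Proposition~\ref{prop:tails}, Lemma~\ref{lem:bulk}, the inequality $|\xi| \leq e$, and the bound on $L$ in~\eqref{eqn:L}. Otherwise $\ve\Lambda \geq c$, and $\iint_K |\xi| \leq C\Lambda \leq C\ve\Lambda^2$.
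\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:elliptic} and~\ref{thm:parabolic}]
A bounded open subset of $\bR^n$ embeds isometrically in a flat torus, and an elliptic solution is a time-independent solution of~\eqref{eqn:AC}. In the parabolic case, we take $U = M$ and $f = 0$, and recall that the energy decreases in time. In both cases Theorem~\ref{thm:general} applies, and its second estimate gives the rate $\ve|\log\ve|$. On $\{|u| \leq 1-b\}$ we have $e_\ve \geq b^2/(2\ve)$, so its first estimate gives the bound on the transition layer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
Apply Theorem~\ref{thm:general} to $u(x) = v(Rx)$ on $B_2$, with $\ve = R^{-1}$ and $f=0$.
\end{proof}

We turn to the optimality of the rates. The logarithm is produced by two parallel sheets whose attraction is balanced by the chemical potential.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
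Let $v_- = -1 + O(\ve)$ be the root of $W' = \ve$ near $-1$, and let
\[
\Phi(v) := W(v) - W(v_-) - \ve (v - v_-).
\]
For small $\ve$, the function $\Phi$ has a double zero at $v_-$ and a simple zero $v_+ \in (0,1)$, and it is positive between them. Since $W(v_+) \leq C\ve$, we have $1 - v_+ \leq C\sqrt{\ve}$. Hence $v'' = W'(v) - \ve$ has an even homoclinic solution with $v(0) = v_+$, $v(\pm\infty) = v_-$ and $\frac12 (v')^2 = \Phi(v)$.

The function $u_\ve(x) := v(x_1/\ve)$ solves the equation with $f \equiv 1$, and
\[
-\xi_\ve = u_\ve - v_- + \ve^{-1} W(v_-) .
\]
Thus $|\xi_\ve| \leq C$ everywhere, and $|\xi_\ve| \geq \frac12$ on $\{u_\ve \geq 0\}$. From $\Phi \leq W$ we get $|v'| \leq 1 - v^2$, so that $\int_\bR (v')^2 \leq 2\sigma$. As $e_\ve = \ve|\nabla u_\ve|^2 - \xi_\ve$, the energy in $B_2$ is uniformly bounded. The bound $|v'| \leq 1-v^2$ also shows that $\{v \geq 0\}$ contains the interval $[-\ell, \ell]$, where $\ell := \artanh v_+ \geq c\, |\log \ve|$. This proves the first lower bound.

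On $\{0 \leq v \leq \frac12\}$ we have $|v'| \leq 1$, so this set has length at least $1$. It lies within distance $C|\log \ve|$ of the origin, because $\Phi(v) \geq c\,(v_+ - v)(1-v)$ on $[0,v_+]$ and $1 - v_+ \geq c\sqrt{\ve}$. This proves the second lower bound.

For $f \equiv 0$, let $w$ be the saddle solution of $\Delta w = W'(w)$ in $\bR^2$ from~\cite{DFP}. It vanishes on two orthogonal lines through the origin and has linear energy growth. In particular, $w(0) = 0$ and $\nabla w(0) = 0$. The functions $u_\ve(x) := w(x_1/\ve, x_2/\ve)$ therefore have bounded energy in $B_2$, and they satisfy $|u_\ve| \leq \frac12$ and $|\xi_\ve| \geq c/\ve$ on $\{x_1^2 + x_2^2 \leq c\,\ve^2\}$. Integrating over this set gives the claim.
\end{proof}

For the last proof, we recall that $c_\ve(p) := \inf_{A \in \cF_p} \max_A E_\ve$. Here $\cF_p$ is the family of compact symmetric subsets of $H^1(M)$ with cohomological $\mathbb{Z}_2$-index at least $p+1$, which is preserved by odd continuous maps~\cite{GG1}. We use two known facts, valid for $n \geq 3$:
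\begin{equation}\label{eqn:known-widths}
\lim_{\ve \to 0} c_\ve(p) = \sigma\, \omega_p(M), \qquad C^{-1} p^{1/n} \leq \omega_p(M) \leq C p^{1/n} .
\end{equation}
The first is~\cite[Theorems 1.1 and 1.2]{Dey}. The second is due to Gromov and Guth, and also follows from~\cite{LMN}.

\begin{proof}[Proof of Corollary~\ref{cor:widths}]
Truncation at $\pm 1$ is odd and continuous on $H^1(M)$, and it decreases the energy. We may therefore modify $W$ outside $[-2,2]$, without changing $c(\ve) := c_\ve(p)$, so that it is even, increasing on $[1,\infty)$ and quadratic at infinity. Then $E_\ve$ is a coercive $C^1$ functional on $H^1(M)$ satisfying the Palais-Smale condition, and its critical points are smooth solutions with $|u| \leq 1$. The function $c$ is locally Lipschitz on $(0,\infty)$, because $E_{\ve'} \leq \max\{\ve/\ve', \ve'/\ve\} E_\ve$.

We bound its derivative by a variant of Struwe's monotonicity argument~\cite{Str}. Let $\ve \leq \ve_0$ be a point of differentiability, set $\Lambda := 1 + c(\ve)$, and let $D(u) := \partial_\ve E_\ve(u) = \ve^{-1} \int \xi_\ve$. By Theorem~\ref{thm:general}, all critical points at the level $c(\ve)$ lie in the open set
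\[
\cN := \{ u \in H^1(M) : |D(u)| < \mu \}, \qquad \text{where } \; \mu := C \Lambda^2 \log \Bigl( 2 + \frac{1}{\ve\Lambda} \Bigr).
\]
The deformation lemma~\cite[Theorem A.4]{Rab} provides $\gamma>0$ and an odd homeomorphism $\Psi$ of $H^1(M)$ such that $E_\ve \circ \Psi \leq E_\ve$ and
\[
\Psi \bigl( \{E_\ve \leq c(\ve) + \gamma\} \setminus \cN \bigr) \subset \{ E_\ve \leq c(\ve) - \gamma \}.
\]
For small $h \neq 0$, choose $A \in \cF_p$ with $\max_A E_{\ve+h} \leq c(\ve+h) + h^2$. Then $\max_A E_\ve \leq c(\ve) + \gamma$. Since $\Psi(A) \in \cF_p$, some $u \in A$ satisfies $E_\ve(\Psi(u)) \geq c(\ve)$, which forces $u \in \cN$ and $E_\ve(u) \geq c(\ve)$. Therefore,
\[
c(\ve+h) + h^2 \geq E_{\ve+h}(u) = E_\ve(u) + h D(u) + O(h^2) \geq c(\ve) - |h| \mu + O(h^2).
\]
Using both signs of $h$, we conclude that $|c'(\ve)| \leq \mu$.

In terms of $y := (1+c)^{-1}$, this reads $|y'(\ve)| \leq C \log(2 + y/\ve)$ almost everywhere, with $C$ independent of $p$. By~\eqref{eqn:known-widths}, $y$ extends continuously to $0$, and $y(0) = (1 + \sigma\omega_p)^{-1}$ is comparable to $p^{-1/n}$. Let $Y := \max_{[0,\ve]} y$. Integration gives
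\[
\max_{[0,\ve]} |y - y(0)| \leq C\ve \log(2 + Y/\ve) \leq \tfrac12 Y + C\ve .
\]
Thus $Y \leq 2y(0) + C\ve$, and so $|y(\ve)/y(0) - 1| \leq C\tau|\log \tau|$ when $\tau = \ve p^{1/n}$ is small. Since $1 + \sigma\omega_p \leq C\omega_p$, the corollary follows.
\end{proof}

\begin{remark}
Theorem~\ref{thm:sharp} shows that the logarithm is necessary as soon as a constant chemical potential is allowed, as in~\cite{HT}. For the subclass $f \equiv 0$, our results determine the rate on the transition layer exactly, but they only place the optimal rate for the full $L^1$ norm between $\ve$ and $\ve|\log\ve|$. We do not know whether the logarithm can be removed in that case, or in Corollary~\ref{cor:widths}.
\end{remark}

\begin{thebibliography}{LMN18}

\bibitem[Che96]{Che} X.~Chen, \emph{Global asymptotic limit of solutions of the Cahn-Hilliard equation}, J. Differential Geom. \textbf{44} (1996).

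\bibitem[CM20]{CM} O.~Chodosh and C.~Mantoulidis, \emph{Minimal surfaces and the Allen-Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. \textbf{191} (2020).

\bibitem[DFP92]{DFP} H.~Dang, P.~C.~Fife, and L.~A.~Peletier, \emph{Saddle solutions of the bistable diffusion equation}, Z. Angew. Math. Phys. \textbf{43} (1992).

\bibitem[DPR16]{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal{A}$-free measures and applications}, Ann. of Math. \textbf{184} (2016).

\bibitem[Dey22]{Dey} A.~Dey, \emph{A comparison of the Almgren-Pitts and the Allen-Cahn min-max theory}, Geom. Funct. Anal. \textbf{32} (2022); arXiv:2004.05120.

\bibitem[Dif26]{Wil} \emph{Diffuse approximation of the Willmore energy via the Allen-Cahn first variation}, preprint (2026), arXiv:2612.31321.

\bibitem[ESS92]{ESS} L.~C.~Evans, H.~M.~Soner, and P.~E.~Souganidis, \emph{Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. \textbf{45} (1992).

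\bibitem[FT26]{FT} B.~Firester and R.~Tsiamis, \emph{The anisotropic Michael-Simon inequality}, preprint (2026), arXiv:2608.31164.

\bibitem[FLS20]{FLS} J.~Fischer, T.~Laux, and T.~M.~Simon, \emph{Convergence rates of the Allen-Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. \textbf{52} (2020).

\bibitem[GG18]{GG1} P.~Gaspar and M.~A.~M.~Guaraco, \emph{The Allen-Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

\bibitem[GG19]{GG2} P.~Gaspar and M.~A.~M.~Guaraco, \emph{The Weyl law for the phase transition spectrum and density of limit interfaces}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem[GR26]{GR} L.~Gennaioli and F.~Rindler, \emph{Concentration phenomena and the Vanishing Mass Conjecture}, preprint (2026), arXiv:2608.20899.

\bibitem[Hui90]{Hui} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

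\bibitem[HT00]{HT} J.~E.~Hutchinson and Y.~Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000).

\bibitem[Ilm93]{Ilm} T.~Ilmanen, \emph{Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. \textbf{38} (1993).

\bibitem[LMN18]{LMN} Y.~Liokumovich, F.~C.~Marques, and A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018).

\bibitem[Mod85]{Mod} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem[MR11]{MR} L.~Mugnai and M.~R\"oger, \emph{Convergence of perturbed Allen-Cahn equations to forced mean curvature flow}, Indiana Univ. Math. J. \textbf{60} (2011).

\bibitem[Rab86]{Rab} P.~H.~Rabinowitz, \emph{Minimax methods in critical point theory with applications to differential equations}, CBMS Regional Conf. Ser. in Math. \textbf{65}, Amer. Math. Soc., 1986.

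\bibitem[Rei77]{Rei} R.~C.~Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977).

\bibitem[RS06]{RS} M.~R\"oger and R.~Sch\"atzle, \emph{On a modified conjecture of De Giorgi}, Math. Z. \textbf{254} (2006).

\bibitem[Son97]{Son} H.~M.~Soner, \emph{Ginzburg-Landau equation and motion by mean curvature, I: Convergence}, J. Geom. Anal. \textbf{7} (1997).

\bibitem[Str88]{Str} M.~Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. \textbf{160} (1988).

\bibitem[Tar79]{Tar} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear analysis and mechanics: Heriot-Watt Symposium, Vol.~IV, Pitman, 1979.

\bibitem[Ton02]{Ton} Y.~Tonegawa, \emph{Phase field model with a variable chemical potential}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{132} (2002).

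\end{thebibliography}

\end{document}
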